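\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{cor}{Corollary}
\newtheorem{duffy}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\begin{document}

\title{Fusion rules for wild branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the ways in which a wild branch point of a Galois cover of curves in characteristic $p$ can break up in a family of constant genus, when $p^2$ does not divide the order of the inertia group. The answer is the fusion rule of $\mathfrak{sl}_2$ at level $p-2$, applied to the upper ramification jumps read modulo $p$. This solves the deformation problem for Artin-Schreier covers and gives all closure relations between the strata of Pries and Zhu.

The same rule governs the last layer of a cyclic cover of degree $p^n$. For large conductors, it also decides with which branch cycles an Artin-Schreier cover can be lifted to characteristic zero.

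In an appendix, we find the exact set of genera for which the moduli space of Artin-Schreier curves is connected.
\end{abstract}

\maketitle

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $G$ be a finite group of $k$-automorphisms of $k[[y]]$. This is the germ of a Galois cover of curves at a point with inertia group $G$. Let $R$ be a complete discrete valuation ring with maximal ideal $\mathfrak m$ and residue field $k$, which we shall freely replace by finite extensions. An $R$-linear action of $G$ on $R[[y]]$ inducing the given one is a \emph{deformation} if $R$ has characteristic $p$, and a \emph{lifting} if $R$ has characteristic $0$. Its generic fibre is an action on the open unit disc. When $p$ divides $|G|$, this action may have several ramification points.

One constraint on these points is the \emph{different criterion} (\cite{Ka}, \S5; \cite{GM1}, I.3.4; see also \cite{Da2}, \S2). Consider a Galois extension of $\mathrm{Frac}\,R[[x]]$ in which $\mathfrak mR[[x]]$ is unramified and inert, with residue extension $k((y))/k((x))$. The degree of the different on the geometric generic fibre is at least that of $k[[y]]/k[[x]]$, and equality holds if and only if the integral closure of $R[[x]]$ is a power series ring $R[[y]]$. For cyclic groups both degrees are computed from conductors. The extension defined by a Witt vector $(u_0,\dots,u_{n-1})$, whose nonzero components have poles of orders $\nu_i$ prime to $p$, has conductor
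\begin{equation}
\label{cond}
1+\max_i\{p^{n-1-i}\nu_i\},
\end{equation}
a formula of Schmid and Brylinski which Garuti \cite{Ga} interprets on a compactification of the Witt group.

\bigskip

The criterion does not say which distributions of the different among several points actually occur. Particular splittings were constructed by Pries and Zhu \cite{PZ}, who raised the question for $G=\mathbf Z/p\mathbf Z$, and by Dang \cite{Da1}. One of them is the step by which Pop \cite{Po} deduced the Oort conjecture from the theorem of Obus and Wewers \cite{OW}; Obus \cite{Ob} extended it to metacyclic groups. For $G=\mathbf Z/p\mathbf Z$, Dang \cite{Da2} showed that a splitting exists if and only if there is a Hurwitz tree of the corresponding type. This leaves systems of polynomial equations to be solved in each case.

We answer the question in closed form for all wild actions with $p^2\nmid|G|$. Thus $G=P\rtimes C$, where $P=\langle\sigma\rangle$ has order $p$ and $C$ is cyclic of order $m$ prime to $p$. Let $e=\mathrm{ord}(\sigma y-y)$ be the conductor of $P$; then $h=e-1$ is prime to $p$ and $h/m$ is the positive upper jump of $G$. In a deformation we may choose $y$ so that $C$ acts linearly. The fixed scheme of $P$ is stable under $C$, so
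$$
\sigma y-y=(\mathrm{unit})\cdot y^{e_0}\prod_{i=1}^r(y^m-b_i)^{e_i},
\qquad e=e_0+m(e_1+\dots+e_r),
$$
with distinct nonzero $b_i\in\mathfrak m$. We call $(e_0;e_1,\dots,e_r)$ the \emph{type} of the deformation. The generic fibre has $r$ branch points with inertia $P$ and conductors $e_1,\dots,e_r$. The origin has inertia $G$ if $e_0>0$, and $C$ if $e_0=0$.

The \emph{weight} of $s\in\mathbf F_p^\times$ is the least integer $w\geq0$ with $w+1\equiv\pm s$. We say that a finite family in $\mathbf F_p$ is \emph{balanced} if its members are nonzero and the sum $\Lambda$ of their weights satisfies one of the following:
\begin{enumerate}
\item $\Lambda\geq p-2$;
\item $\Lambda$ is even and no weight exceeds $\Lambda/2$.
\end{enumerate}
Members of weight $0$ play no role in this condition.

\begin{thm}
\label{main}
Let $G=P\rtimes C$ act on $k[[y]]$ as above. Let $e_0\geq0$ and $e_1,\dots,e_r\geq1$ be integers with $e=e_0+m(e_1+\dots+e_r)$. The action has a deformation of type $(e_0;e_1,\dots,e_r)$ if and only if
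\begin{equation}
\label{family}
\left(\frac{e-1}m,\ \frac{e_0-1}m,\ e_1-1,\ \dots,\ e_r-1\right)
\end{equation}
is balanced modulo $p$.
\end{thm}

For example, $r$ Artin-Schreier branch points of conductor $2$ can merge into one without loss of genus exactly when $r\equiv0$ or $1\bmod p$.

Let $\mathcal{AS}_g$ be the moduli space of Artin-Schreier curves of genus $g=(p-1)(d-2)/2\geq2$. It is the union of irreducible strata $\mathcal{AS}_E$, where $E$ runs over the partitions of $d$ into parts $\not\equiv1\bmod p$ and lists the conductors of the branch points \cite{PZ}. A splitting $e=e_1+\dots+e_r$ of a part will be called balanced if $(e-1,e_1-1,\dots,e_r-1)$ is.

\begin{thm}
\label{moduli}
\begin{enumerate}
\item $\mathcal{AS}_E$ meets the closure of $\mathcal{AS}_{E'}$ if and only if $E'$ is obtained by balanced splittings of the parts of $E$. It is then contained in that closure.
\item For $p\geq5$, the space $\mathcal{AS}_g$ is connected if and only if $g=(p-1)/2$ or $g>(p-1)(p-2)$.
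\end{enumerate}
\end{thm}

In (2), the disconnectedness and the case $p=5$ are due to Dang. For $p>5$ he proved connectedness when $g\geq(p^3-2p^2+p-8)(p-1)/8$ and left the intermediate range open \cite{Da1}, \cite{Da2}. For $p\leq3$ the space is always connected \cite{PZ}, \cite{Da1}.

Finally, an automorphism of order $p$ can always be lifted \cite{OSS}. Fix a primitive $p$-th root of unity $\zeta\in R$. A lifting $\sigma$ has $e$ simple fixed points $y_j$, and its \emph{Hurwitz data} are the $a_j\in\mathbf F_p^\times$ with $\sigma'(y_j)^{a_j}=\zeta$. Green and Matignon \cite{GM2} and Henrio \cite{He} related their possible values to the existence of certain differential forms.

\begin{thm}
\label{lift}
Let $\sigma$ be an automorphism of $k[[y]]$ of order $p$ and conductor $e$, and let $a_1,\dots,a_e\in\mathbf F_p^\times$. If $\sigma$ has a lifting with these Hurwitz data, then $\sum a_j=0$ and $(e-1,ca_1,\dots,ca_e)$ is balanced for every $c\in\mathbf F_p^\times$. The converse holds if some value occurs at least $(p-2)^2$ times among the $a_j$, in particular if $e\geq p^3$.
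\end{thm}

We do not prove the converse for the remaining small conductors. For cyclic groups of order $p^n$ we treat only the deformations in which the branch point of the subcover of degree $p^{n-1}$ does not split (Corollary~\ref{tower}).

\bigskip

The passage from automorphisms of discs to exact differentials comes from \cite{GM2}, \cite{He}, \cite{BW} and \cite{Da2}; we give direct proofs of what we need. Moduli of such differentials are studied by Hippold \cite{Hi}, and their relation to dormant Miura opers by Wakabayashi \cite{Wa}. To produce them, we start from the rational functions with prescribed ramification found by Mochizuki \cite{Mo} and Osserman \cite{Os}, and use the nonvanishing of the Euler characteristic of $M_{0,n}$. This argument was suggested by the factor $(n-3)!$ in the formula of \cite{PPZ} for Witten's class in genus $0$.

\bigskip
\bigskip

The three theorems rest on the following notion.

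\begin{duffy}
A family of integers $n_1,\dots,n_r\geq0$, with sum $N$, is exact if there are distinct $a_1,\dots,a_r\in k$ such that $u=\prod(x-a_i)^{n_i}$ is a derivative.
\end{duffy}

A rational function is a derivative if and only if it is killed by $(d/dx)^{p-1}$. For a polynomial, this means that no monomial $x^{lp-1}$ occurs. Exactness depends only on the $n_i\bmod p$ and, by the Nullstellensatz, not on the algebraically closed field $k$. It implies that the $n_i+1$ and $N+1$ are prime to $p$.

\begin{prop}
\label{exact}
The family $(n_1,\dots,n_r)$ is exact if and only if $(N+1,n_1+1,\dots,n_r+1)$ is balanced.
\end{prop}

The proof requires four lemmas.

\begin{lemma}
\label{rank}
Suppose that $0\leq n_i\leq p-2$ and $p\nmid N+1$. The map sending $(a_i)$ to the coefficients of $x^{lp-1}$ in $u$, for $0<lp\leq N$, has surjective differential wherever the $a_i$ are distinct. This remains true if one $a_i$ is kept fixed.
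\end{lemma}

\noindent
Proof: The derivatives $\partial u/\partial a_i$ span the space $V$ of polynomials of degree $<N$ divisible by $\prod_{n_i>0}(x-a_i)^{n_i-1}$. Let $A$ be a polynomial of degree $<N$. As $n_i<p$, the Chinese remainder theorem gives $B$ of degree $<N$ with $B'\equiv A\bmod(x-a_i)^{n_i-1}$ whenever $n_i>0$. Then $A-B'$ lies in $V$ and has the same coefficients of $x^{lp-1}$ as $A$. This proves surjectivity. The vector $(1,\dots,1)$ is in the kernel, since $\sum\partial u/\partial a_i=-u'$; this gives the last assertion.

\begin{lemma}
\label{glue}
Let $(n_i)_{i\in I}$ be exact, with sum $N_I$. If the family formed by $N_I$ and $(n_j)_{j\in J}$ is exact, so is $(n_i)_{i\in I\sqcup J}$.
\end{lemma}

\noindent
Proof: We may assume that the $n_i$ and $n_j$ lie in $[0,p-2]$. Put
$$
u=\prod_{i\in I}(x-\epsilon b_i)^{n_i}\prod_{j\in J}(x-c_j)^{n_j}.
$$
For $0<lp\leq N$, let $E_l(\epsilon,b,c)$ be the coefficient of $x^{lp-1}$ in $u$, divided by $\epsilon^{N_I-lp+1}$ if $lp\leq N_I$. These are polynomials. At $\epsilon=0$, $E_l$ is the coefficient of $x^{lp-1}$ in
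$$
\prod_J(-c_j)^{n_j}\prod_I(x-b_i)^{n_i}\quad(lp\leq N_I),
\qquad
x^{N_I}\prod_J(x-c_j)^{n_j}\quad(lp>N_I).
$$
By hypothesis the $E_l$ have a common zero $(0,b,c)$ where the $b_i$ are distinct and the $c_j$ are distinct and nonzero. At this point, Lemma~\ref{rank} shows that the first group of equations has maximal rank in $b$. The second group does not involve $b$. It has maximal rank in $c$, by the same lemma applied after removing a power of $x^p$ from $x^{N_I}$. So the scheme $\{E_l=0\}$ is smooth over the $\epsilon$-line at our point, and contains points with $\epsilon\neq0$ at which the $\epsilon b_i$ and $c_j$ are all distinct.

\bigskip

Let $a_1,\dots,a_r$ be distinct elements of a valued field of residue characteristic $p$. A \emph{cluster} is a set of at least two of them cut out by a closed disc. Its \emph{coordinate} is $\xi=(x-a)/\epsilon$, where $a$ is a point of the cluster and $|\epsilon|$ is the diameter. The \emph{reduction} $\bar v$ of a nonzero function $v$ at the cluster is obtained by scaling $v$ to have Gauss norm $1$ in $\xi$ and reducing; it is defined up to a constant. For $u=\prod(x-a_i)^{n_i}$ it is $\prod(\xi-\xi_i)^{n_i}$, the product being over the cluster and $\xi_i$ being the residue class of $(a_i-a)/\epsilon$.

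\begin{lemma}
\label{cluster}
If $r\geq2$ and the reduction of $u$ at every cluster is a derivative, then $(n_1,\dots,n_r)$ is exact.
\end{lemma}

\noindent
Proof: At the cluster of all the $a_i$, group the indices according to the value of $\xi_i$. The sums of the $n_i$ over these groups form an exact family. Each group with more than one element is a smaller cluster, and so gives an exact family by induction. Apply Lemma~\ref{glue} to each such group in turn.

\bigskip

Suppose that $p$ is odd and put $\ell=p-2$. A \emph{label} of $s\in\mathbf F_p^\times$ is an integer $\lambda\in[0,\ell]$ with $\lambda+1\equiv\pm s$. There are two: the weight $w$, and $\ell-w$, which is larger and of the other parity. For a family in $\mathbf F_p^\times$, the least odd sum of labels is $\Lambda$ if $\Lambda$ is odd, and $\Lambda+\ell-2\max w$ otherwise. Therefore the family is balanced if and only if
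\begin{equation}
\label{odd}
\textrm{every choice of labels with odd sum has sum at least }\ell.
\end{equation}

Let $\lambda_1,\dots,\lambda_n\in[0,\ell]$ have even sum. Let $\mathcal N(\lambda_1,\dots,\lambda_n)$ be the number of separable maps $\mathbf P^1\to\mathbf P^1$, up to automorphisms of the target, with ramification indices $\lambda_i+1$ at $n$ general points and no other ramification. By \cite{Os}, Theorem 1.4,
$$
\mathcal N(\lambda_1,\dots,\lambda_n)=\sum_\mu
\mathcal N(\lambda_1,\dots,\lambda_{n-2},\mu)\,
\mathcal N(\lambda_{n-1},\lambda_n,\mu),
$$
where $\mu\in[0,\ell]$ has the parity of $\lambda_{n-1}+\lambda_n$. Moreover $\mathcal N(\lambda_1,\lambda_2,\lambda_3)$ is $1$ if the $\lambda_i$ satisfy the triangle inequalities and have sum at most $2\ell$, and is $0$ otherwise. (Entries equal to $0$ may simply be deleted.) These are the fusion rules of $\mathfrak{sl}_2$ at level $\ell$. The next lemma is the familiar condition for their nonvanishing.

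\begin{lemma}
\label{fusion}
If $\lambda_1,\dots,\lambda_n$ $(n\geq3)$ are labels of a balanced family and have even sum, then $\mathcal N(\lambda_1,\dots,\lambda_n)>0$.
\end{lemma}

\noindent
Proof: For a nonempty family $\alpha$ of labels, let $\mathrm{ev}(\alpha)$, resp. $\mathrm{od}(\alpha)$, be the least sum obtained by changing $\lambda$ to $\ell-\lambda$ in an even, resp. odd, number of places. Condition (\ref{odd}) reads $\mathrm{od}(\lambda_1,\dots,\lambda_n)\geq\ell$. For $n=3$ this is the condition for $\mathcal N=1$.

For $n>3$, put $\alpha=(\lambda_{n-1},\lambda_n)$ and $\beta=(\lambda_1,\dots,\lambda_{n-2})$. By hypothesis, $\mathrm{ev}(\alpha)+\mathrm{od}(\beta)$ and $\mathrm{od}(\alpha)+\mathrm{ev}(\beta)$ are at least $\ell$. So are $\mathrm{ev}(\alpha)+\mathrm{od}(\alpha)$ and $\mathrm{ev}(\beta)+\mathrm{od}(\beta)$, because an even and an odd set of places differ somewhere. The number $\mu=\min\{\mathrm{ev}(\alpha),\mathrm{ev}(\beta)\}$ lies in $[0,\ell]$ and has the parity of $\lambda_{n-1}+\lambda_n$. We get
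$$
\mathrm{od}(\alpha,\mu)=\min\{\mathrm{od}(\alpha)+\mu,\ \mathrm{ev}(\alpha)+\ell-\mu\}\geq\ell,
$$
and likewise $\mathrm{od}(\beta,\mu)\geq\ell$. The lemma follows by induction.

\bigskip

\noindent
\textbf{Proof of Proposition~\ref{exact}.}
The cases $r=1$ and $p=2$ are clear, since a square is a derivative in characteristic $2$. Let $p$ be odd and $r\geq2$.

Suppose that $u\,dx$ is exact. Put $a_0=\infty$, and then change the coordinate so that $a_0,\dots,a_r$ are all finite. Choose labels $\lambda_0,\dots,\lambda_r$ of $N+1,n_1+1,\dots,n_r+1$. Multiplying our form by a $p$-th power, we obtain an exact form
$$
\prod_{i\notin T}(x-a_i)^{\lambda_i}\prod_{i\in T}(x-a_i)^{-\lambda_i-2}\,dx
$$
for some set $T$, whose order at $\infty$ is divisible by $p$. Integrating partial fractions gives a primitive $f=A/B$ with $B=\prod_T(x-a_i)^{\lambda_i+1}$, and
$$
A'B-AB'=\prod_{i=0}^r(x-a_i)^{\lambda_i}.
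$$
As long as the degrees of $A$ and $B$ are congruent modulo $p$, we can lower one of them by subtracting a $k[x^p]$-multiple of the other polynomial, without changing this Wronskian. We reach a pair $A_1,B_1$ with incongruent degrees, and then $\deg A_1+\deg B_1=\sum\lambda_i+1$.

At $\infty$, the function $f$ is the sum of a $p$-th power and a series of order $\equiv1\bmod p$. Hence $A_1/B$ and $B_1/B$, which lie in $k[x^p]f+k[x^p]$, have orders $\equiv0$ or $1$. It follows that $\deg A_1-\deg B_1\equiv\pm1\bmod p$. If $\sum\lambda_i$ is odd, this difference is even, so its absolute value is at least $p-1$. Thus $\sum\lambda_i\geq p-2$, which is (\ref{odd}).

\smallskip

Conversely, suppose that the family is balanced, and choose labels $\lambda_0,\dots,\lambda_r$ with even sum. Let $a_0=\infty$, $a_1=0$, $a_2=1,a_3,\dots,a_r$ be the generic point of $M_{0,r+1}$, and let $u=\prod_{i\geq1}(x-a_i)^{n_i}$. By Lemma~\ref{fusion}, over a finite extension $L$ of $k(a_3,\dots,a_r)$ there is a separable rational function $f$ with indices $\lambda_i+1$ at the $a_i$, unramified elsewhere. For a nonzero rational function $v$, put
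$$
S(v)=\left(\frac{v'}v\right)'-\frac12\left(\frac{v'}v\right)^2,
$$
so that $S(f')$ is the Schwarzian derivative of $f$. We shall use the following fact:
\begin{equation}
\label{schwarz}
\textrm{if }S(v_1)=S(v_2)\textrm{ and }v_2\textrm{ is a derivative, then so is }v_1.
\end{equation}
Indeed, let $A=v_1'/v_1-v_2'/v_2$. If $A=0$, then $v_1/v_2$ has derivative zero. Otherwise the hypothesis reads $A'=Av_2'/v_2+A^2/2$, which gives $(2v_1/A)'=v_1$.

If $v$ has order $\nu$ at $a$, the coefficient of $(x-a)^{-2}$ in $S(v)$ is $(1-(\nu+1)^2)/2$. If $v$ has degree $\nu$, the same number is the coefficient of $x^{-2}$ at infinity. Also, $S(f')$ is regular at the simple poles of $f$. By the choice of the labels, the quadratic differential
$$
q=\bigl(S(f')-S(u)\bigr)\,dx^2
$$
therefore has at most simple poles at $a_0,\dots,a_r$, and no others. If $r=2$, then $q=0$ and (\ref{schwarz}) ends the proof. Assume $r\geq3$.

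Let $\mathcal Q$ be the direct image on $\overline M_{0,r+1}$ of the sheaf $\omega^{\otimes2}(\sum a_i)$ on the universal stable curve. It is a vector bundle of rank $r-2$, defined over $\mathbf Z$, and its formation commutes with base change. Over $\mathbf C$ it is the cotangent bundle with logarithmic poles along the boundary. Hence, in every characteristic, the integer $\deg c_{r-2}(\mathcal Q)$ equals
$$
(-1)^{r}\chi(M_{0,r+1}(\mathbf C))=(r-2)!\neq0.
$$
Let $Z$ be the normalization of $\overline M_{0,r+1}$ in $L$. Then $q$ is a rational section of the pull-back $\mathcal Q_Z$.

We claim that $q$ is regular. Let $\mathcal O\supset k$ be a discrete valuation ring of $L$. The components of the special fibre of the stable model over $\mathcal O$ correspond to the clusters of $a_1,\dots,a_r$. If $\xi$ is the coordinate of a cluster, $d\xi^2$ generates $\omega^{\otimes2}$ at the generic point of that component. Writing $S_\xi$ for the operator $S$ in the variable $\xi$, we have $q=(S_\xi(f')-S_\xi(u))\,d\xi^2$. The operator $S_\xi$ is insensitive to constant factors, and $d/d\xi$ preserves the valuation ring of the Gauss norm. So $q/d\xi^2$ is integral, with residue class $S(\overline{f'})-S(\bar u)$. The stable model and $Z$ are normal, and the claim follows.

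The top Chern class of $\mathcal Q_Z$ is nonzero, so $q$ vanishes at a closed point $z\in Z$. Take for $\mathcal O$ a discrete valuation ring of $L$ dominating $\mathcal O_{Z,z}$. Then $S(\overline{f'})=S(\bar u)$ at every cluster. Now $\overline{f'}$ is killed by $(d/d\xi)^{p-1}$, because $f'$ is. By (\ref{schwarz}), $\bar u$ is a derivative at every cluster, and Lemma~\ref{cluster} shows that the family is exact.

\bigskip
\bigskip

To go from differentials to covers we use Hensel's lemma. Let $d_1,\dots,d_s\geq2$ be integers $\not\equiv1\bmod p$ with sum $e$. The functions
\begin{equation}
\label{partial}
f=\sum_{i=1}^s\sum_{l=1}^{d_i-1}c_{il}\,(\xi-\alpha_i)^{-l}=\sum_{l\geq1}f_l\,\xi^{-l}
\end{equation}
depend on $e$ parameters $\alpha_i,c_{il}$, and the $f_l$ are polynomials in these parameters.

\begin{lemma}
\label{jets}
The map $(\alpha_i,c_{il})\mapsto(f_1,\dots,f_e)$ is \'etale at the points where the $\alpha_i$ are distinct and the $c_{i,d_i-1}$ are nonzero.
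\end{lemma}

\noindent
Proof: As $p\nmid d_i-1$, the partial derivatives of $f$ form a basis of the space of functions $A/\prod(\xi-\alpha_i)^{d_i}$ with $\deg A<e$. A nonzero function in this space vanishes to order at most $e$ at infinity.

\bigskip

Suppose that $d\xi/\prod(\xi-\alpha_i)^{d_i}$ is exact, with distinct $\alpha_i\in k$. It has a primitive (\ref{partial}) to which the lemma applies. Since $f'=\xi^{-e}+\cdots$, we can write
\begin{equation}
\label{expand}
f=g^p+f_h\xi^{-h}+f_e\xi^{-e}+\cdots,\qquad h=e-1,\quad f_h\neq0,
\end{equation}
where $g\in\xi^{-1}k[\xi^{-1}]$ has degree $<h/p$ in $\xi^{-1}$.

\bigskip

\noindent
\textbf{Proof of Theorem~\ref{main}.}
The case $r=0$ is trivial, so let $r\geq1$. By Proposition~\ref{exact}, the family (\ref{family}) is balanced if and only if $(n_0,\dots,n_r)$ is exact, where
\begin{equation}
\label{ni}
m(n_0+1)\equiv1-e_0,\qquad n_i\equiv-e_i\quad(i\geq1)\pmod p.
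\end{equation}

Suppose that a deformation of the given type exists. The invariants of $P$ form the ring $R[[x]]$, where $x=\prod_{\tau\in P}\tau y$. Computing the different of $R[[y]]/R[[x]]$ in two ways, we find
\begin{equation}
\label{different}
dx/dy=(\mathrm{unit})\cdot(\sigma y-y)^{p-1}.
\end{equation}
The function $\phi=y^{p(m-1)}x$ is invariant under $C$, so it is a power series in $z=y^m$. From $d\phi=y^{p(m-1)}dx$ we get
$$
d\phi/dz=(\mathrm{unit})\cdot z^{n_0}\prod_{i=1}^r(z-b_i)^{n_i},
$$
with $n_i=(p-1)e_i$ and $m(n_0+1)=p(m-1)+(p-1)e_0+1$. These exponents satisfy (\ref{ni}). At each cluster of $\{0,b_1,\dots,b_r\}$ the unit reduces to a constant, and $d\phi/d\xi$ contains no monomial $\xi^{lp-1}$. By Lemma~\ref{cluster}, the family $(n_0,\dots,n_r)$ is exact.

\smallskip

For the converse, we first put the action in normal form. Let $\gamma$ generate $C$ and write $\gamma^{-1}\sigma\gamma=\sigma^\chi$ with $\chi\in\mathbf F_p^\times$. The solutions $w\in k((y))$ of $\sigma w=w+1$ with the least possible pole order, namely $h$, form an affine space stable under $w\mapsto\chi^{-1}\gamma w$. By averaging we find one with $\gamma w=\chi w$. Define a uniformizer $x$ of $k((y))^P$ by $w^p-w=x^{-h}$. Then $\gamma x=\rho x$, where $\rho$ is a primitive $m$-th root of unity with $\rho^{-h}=\chi$.

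Choose distinct nonzero $b_i\in k$ such that $z^{n_0}\prod(z-b_i)^{n_i}dz$ is exact. Substituting $z=\xi^m$ and multiplying by a $p$-th power, we see from (\ref{ni}) that
$$
\xi^{-e_0}\prod_{i=1}^r(\xi^m-b_i)^{-e_i}\,d\xi
$$
is exact. This form is multiplied by $\chi$ under $\xi\mapsto\rho\xi$. By averaging, we may take its primitive (\ref{partial}) with $f(\rho\xi)=\chi f(\xi)$. The function $g$ of (\ref{expand}) has the same property, since $\chi^p=\chi$.

Let $R=k[[t]]$, $\theta=t^h$ and $\epsilon=t^p$. By Lemma~\ref{jets}, the parameters of $f$ lift uniquely to $R$ so that the resulting function $\tilde f$ satisfies
$$
\tilde f\equiv f-\theta^{p-1}g\pmod{\xi^{-e-1}}.
$$
Uniqueness implies $\tilde f(\rho\xi)=\chi\tilde f(\xi)$. Put $\xi=x/\epsilon$ and consider the cover
$$
W^p-W=\theta^{-p}\tilde f(x/\epsilon).
$$
The group $G$ acts on it by $\sigma W=W+1$, $\gamma W=\chi W$ and $\gamma x=\rho x$. The poles of the right hand side lie in the open unit disc. They are the origin, with order $e_0-1$, if $e_0>0$, and $r$ free orbits of $C$, with orders $e_i-1$. These orders are prime to $p$, so the generic conductors are the required ones. On the other hand, $w=W-g/\theta$ satisfies
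$$
w^p-w=\theta^{-p}(\tilde f-g^p+\theta^{p-1}g)
=f_hx^{-h}+\sum_{l>h}\tilde f_l\,\epsilon^{l-h}x^{-l},
\qquad\tilde f_l\in R.
$$
Modulo $t$, and after rescaling $x$, this is the given action. The different of the $P$-cover has degree $(p-1)e$ on both fibres, so the different criterion shows that we have a deformation.

\bigskip

Part (1) of Theorem~\ref{moduli} is now the case $m=1$, $e_0=0$. Indeed, by \cite{Da1}, Proposition 3.4 and Corollary 3.6 (see also \cite{Da2}, \S2), $\mathcal{AS}_E$ is either contained in the closure of $\mathcal{AS}_{E'}$ or disjoint from it, and it is contained in it exactly when $E'$ is obtained from local deformations at the branch points. Part (2) is proved in the appendix.

\begin{cor}
\label{tower}
Let $\mathbf Z/p^n\mathbf Z$, $n\geq2$, act on $k[[y]]$ with conductor $e$, and let $\nu+1$ be the conductor of the subcover of degree $p^{n-1}$. Let $r\geq1$. The following are equivalent:
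\begin{enumerate}
\item There is a deformation whose generic branch points are one totally ramified point, of conductor $e_0$, and $r$ points with inertia of order $p$ and conductors $e_1,\dots,e_r$.
\item $e=e_0+\dots+e_r$ is a balanced splitting and $e_0>p\nu+1$.
\end{enumerate}
\end{cor}

\noindent
Proof: Assume (1), and place the totally ramified point at the origin of the quotient $\mathrm{Spec}\,R[[x]]$. The different criterion, applied to each subcover, shows that the sum of the conductors is preserved at each level. So $e=\sum e_i$, and the subcover of degree $p^{n-1}$ has conductor $\nu+1$ on both fibres. This subcover is \'etale over $R[[x]][1/x]$. After enlarging $R$, it is given by a Witt vector whose components lie in $x^{-1}R[x^{-1}]$ and involve only exponents prime to $p$. Appending a zero component gives a character of order $p^n$ which, by (\ref{cond}), has conductor $p\nu+1$ on both fibres. It differs from the character of our cover by a character $\psi$ killed by $p$.

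By (\ref{cond}) again, $e>e_0\geq p\nu+1$. Hence $\psi$ has conductor $e$ on the special fibre. On the generic fibre its conductors are $e_1,\dots,e_r$ and, at the origin, at most $e_0$. The different criterion forces equality there and shows that $\psi$ defines a deformation. By Theorem~\ref{main} the splitting is balanced. In particular $e_0\neq p\nu+1$.

Assume (2). As above, the given character is the sum of a character of conductor $p\nu+1$ and a character $\psi$ of order $p$ and conductor $e$. Keep the first one constant, and deform $\psi$ by Theorem~\ref{main}, with the point of conductor $e_0$ at the origin. The sum has the required conductors and satisfies the different criterion.

\bigskip

\noindent
\textbf{Proof of Theorem~\ref{lift}.}
Let $\sigma$ be a lifting, so that $\sigma y-y$ is a unit times $\prod(y-y_j)$. Formula (\ref{different}) still holds. Consider a cluster of fixed points, and let $Q(\xi)$ be the monic reduction of $\prod(y-y_j)$ there.

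Suppose first that $Q$ has a multiple root. Centre the coordinate $y=y_j+\epsilon\xi$ at a fixed point above this root. Since $x-x(y_j)$ is a unit times $(y-y_j)^p$, its expansion $\sum c_l\xi^l$ has $|c_l|<|c_p|$ for $l>p$. So the reduction $Q^{p-1}$ of $dx/d\xi$ contains no monomial $\xi^{lp-1}$ with $l\geq2$. Nor does it contain $\xi^{p-1}$, because $\xi^2$ divides $Q$. Thus $Q^{p-1}$ is a derivative, and in particular $Q$ has no simple root.

Suppose next that the roots $\xi_j$ of $Q$ are simple, and call such a cluster \emph{terminal}. For $y_i,y_j$ in the cluster, the quotient $(\sigma'(y_i)-1)/(\sigma'(y_j)-1)$ reduces to $Q'(\xi_i)/Q'(\xi_j)$. By the definition of the Hurwitz data it also reduces to $a_j/a_i$. Therefore, summing over the cluster,
$$
\sum_j\frac{a_j}{\xi-\xi_j}=\frac\kappa Q\qquad\textrm{for some }\kappa\in k^\times.
$$
It follows that these $a_j$ have sum zero. Moreover, for $c\in\mathbf F_p^\times$, the function $\prod(\xi-\xi_j)^{ca_j-1}$ is a nonzero multiple of the derivative of $\prod(\xi-\xi_j)^{ca_j}$.

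A fixed point gives a simple root at the smallest cluster containing it, so the terminal clusters form a partition of the fixed points. Hence $\sum a_j=0$. Choose integers $n_j\geq0$ congruent to $ca_j-1$. The reduction of $\prod(y-y_j)^{n_j}$ is a derivative at each terminal cluster. At any other cluster it equals $Q^{p-1}$ up to a $p$-th power, so it is again a derivative. As $\sum n_j+1\equiv1-e$, Lemma~\ref{cluster} and Proposition~\ref{exact} give the first assertion.

\smallskip

For the converse, call \emph{block} a minimal nonempty subfamily of the $a_j$ with sum zero. Its size lies between $2$ and $p$. We first partition the $a_j$ into blocks whose sizes $d_1,\dots,d_s$ form a balanced splitting of $e$. For this purpose we may scale the $a_j$ so that $1$ occurs at least $(p-2)^2$ times. An element $a\in[2,p-2]$, together with $p-a$ copies of $1$, forms a block of size $d$ such that $d-1$ has the same weight as $a$.

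If at least $p-2$ of the $a_j$ differ from $\pm1$, we form such blocks for $p-2$ of them and partition the rest arbitrarily; then $\Lambda\geq p-2$. Otherwise we form such blocks for all of them. The remaining blocks consist of elements $\pm1$, so they have size $2$ or $p$ and contribute weight $0$. The nonzero weights are then those of $(e-1,a_1,\dots,a_e)$, which is balanced by hypothesis.

By Proposition~\ref{exact}, there is now a function $f$ as in (\ref{partial}) and (\ref{expand}). Lift the original $a_j$ to integers with sum zero on each block $B_i$, and define polynomials $E_{il}$ with integer coefficients by
$$
\prod_{j\in B_i}(1-\beta_jT)^{a_j}=\sum_{l\geq0}E_{il}(\beta)\,T^l.
$$
Following \cite{He}, we solve $E_{i1}=\dots=E_{i,d_i-2}=0$ over $k$. Set one $\beta_j$ in the block equal to $0$. These $d_i-2$ homogeneous equations have a nonzero solution in the other $d_i-1$ variables. Logarithmic differentiation gives $\sum_{B_i}a_j\beta_j^l=0$ for $0\leq l\leq d_i-2$. Collect equal values of the $\beta_j$; by minimality, their coefficients are nonzero. The Vandermonde determinant then shows that the $\beta_j$ are distinct and that $E_{i,d_i-1}\neq0$. After scaling, $E_{i,d_i-1}=c_{i,d_i-1}$. The series $T/(1-\beta_jT)$ attached to the $d_i-1$ free variables are independent modulo $T^{d_i}$, so the Jacobian of $E_{i1},\dots,E_{i,d_i-1}$ in these variables is invertible.

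Let $\pi=\zeta-1$. In a finite extension $R$ of $W(k)[\zeta]$, choose $\theta,\epsilon_i,\epsilon$ with
$$
|\pi|<|\theta|<1,\qquad\epsilon_i^{d_i-1}=\theta^p,\qquad\theta^p\epsilon^h=\pi^p.
$$
Regard the $\alpha_i$, the $c_{il}$ and the free $\beta_j$ as unknowns. With $T_i=(\xi-\alpha_i)^{-1}$, put
$$
\Phi_i=\sum_{l=1}^{d_i-1}c_{il}T_i^l+\sum_{l\geq d_i}E_{il}(\beta)\,\epsilon_i^{l-d_i+1}T_i^l,
\qquad
\prod_i(1+\theta^p\Phi_i)=1+\theta^p\Phi.
$$
The coefficients of $\Phi$, as a series in $\xi^{-1}$, are polynomials over $R$ in the unknowns. Modulo $\mathfrak m$ they are the $f_l$ of (\ref{partial}). Lift $g$, $f_h$ and $f_e$ to $R$, and impose
\begin{gather*}
E_{il}(\beta)=c_{il}\,\epsilon_i^{d_i-1-l}\qquad(1\leq l<d_i),\\
\Phi\equiv\theta^{-p}\bigl((1+\theta g)^p-1\bigr)+f_h\xi^{-h}+f_e\xi^{-e}\pmod{\xi^{-e-1}}.
\end{gather*}
As $|p|<|\theta|^{p-1}$, the last expression is integral and reduces to $f$ modulo $\xi^{-e-1}$. So we have a solution over $k$. The Jacobian there is block triangular, and it is invertible by Lemma~\ref{jets} and the preceding paragraph. Hensel's lemma provides a solution over $R$. For this solution,
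$$
F=\prod_i\prod_{j\in B_i}(\xi-\alpha_i-\epsilon_i\beta_j)^{a_j}=1+\theta^p\Phi.
$$
Substituting $\xi=x/\epsilon$, we obtain
$$
F/(1+\theta g)^p=1+\pi^pH,\qquad H\equiv f_hx^{-h}\bmod\mathfrak m.
$$
The Kummer cover defined by $F$ can thus be written $(1+\pi w)^p=1+\pi^pH$, and it reduces to $w^p-w=f_hx^{-h}$. It has exactly $e$ branch points in the open unit disc, with exponents $a_j$. By the different criterion, the automorphism multiplying $F^{1/p}$ by $\zeta$ is a lifting of $w\mapsto w+1$, and its Hurwitz data are the $a_j$. By the normal form used in the proof of Theorem~\ref{main}, the automorphism $w\mapsto w+1$ is conjugate to $\sigma$.

\bigskip
\bigskip
\bigskip

\appendix

\noindent
{\bf Appendix: Connectedness of the moduli space of Artin-Schreier curves.}

\bigskip
\bigskip

We prove part (2) of Theorem~\ref{moduli}. Let $p\geq5$ and $g=(p-1)(d-2)/2$. For $d=3$ there is a single stratum. For $4\leq d\leq2p-2$ the space is disconnected by \cite{Da2}. It remains to prove connectedness for $d\geq2p-1$. Write $\sim$ for the equivalence relation on partitions generated by balanced splittings. By part (1), it suffices to show that all partitions of $d$ into parts $\not\equiv1\bmod p$ are equivalent.

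\begin{lemma}
\label{merge}
Let $r\geq2$ and $2\leq e_i\leq p+2-r$. If $e=e_1+\dots+e_r$ satisfies $p+r\leq e\leq2p$, this splitting is balanced.
\end{lemma}

\noindent
Proof: Take the labels $e_i-2$ and $2p-e$. Their sum is $2(p-r)\leq2\ell$, and none exceeds $p-r$. Changing one label $\lambda$ gives the sum $2(p-r)+\ell-2\lambda\geq\ell$. Changing three or more gives at least $3\ell-2(p-r)\geq\ell$. So (\ref{odd}) holds.

\bigskip

We always have $(a+p)\sim(a,p)$, the weights being $w,w,0$. So we need only consider partitions with parts at most $p$. The case $r=2$ of the lemma gives
\begin{equation}
\label{move}
(a,b)\sim(p,a+b-p)\qquad\textrm{if }a,b\leq p\textrm{ and }a+b\geq p+2.
\end{equation}

We first create a part equal to $p$. Order the parts as $e_1\geq e_2\geq\cdots$. Since $\sum(e_i-1)\geq d/2>p-1$, there is a least $r$ with $\sum_{i\leq r}(e_i-1)\geq p$, and $r\geq2$. From $\sum_{i<r}(e_i-1)\leq p-1$ we get $e_1\leq p+2-r$ and $(r-1)(e_r-1)\leq p-1$. The latter implies $(r-1)+(e_r-1)\leq p$, whence
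$$
p+r\leq e_1+\dots+e_r\leq(p-1)+(e_r-1)+r\leq2p.
$$
By Lemma~\ref{merge} these $r$ parts merge into one, from which a part $p$ splits off.

Now suppose that the partition contains $p$ and two parts $a\leq b<p$. In the first two of the following cases, the number of parts smaller than $p$ decreases.
\begin{enumerate}
\item If $a+b\geq p+2$, apply (\ref{move}).
\item If $a+b\leq p$, then (\ref{move}) and the case $r=3$ of the lemma give
$$
(p,a,b)\sim(p-1,a+1,b)\sim(p+a+b)\sim(p,a+b).
$$
\item If $a+b=p+1$ and $a\geq3$, then (\ref{move}) gives
$$
(p,a,b)\sim(p-1,a,b+1)\sim(p,a-1,b+1).
$$
\end{enumerate}
Repeating the last step, we may replace any pair with sum $p+1$ by $(2,p-1)$. If there is a third part $c<p$, then case (2) applies to $(2,c)$ or case (1) applies to $(c,p-1)$.

We thus reach a partition whose parts smaller than $p$ are none at all, a single part, or the pair $(2,p-1)$. There is only one such partition of $d$, as one sees from $d\bmod p$. This completes the proof.

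\begin{thebibliography}{99}

\bibitem{BW} I. Bouw, S. Wewers, \emph{The local lifting problem for dihedral groups}, Duke Math. J. 134 (2006).

\bibitem{Da1} H. Dang, \emph{Connectedness of the moduli space of Artin-Schreier curves of fixed genus}, J. Algebra 547 (2020).

\bibitem{Da2} H. Dang, \emph{Hurwitz trees and deformations of Artin-Schreier covers}, arXiv:2002.03719.

\bibitem{Ga} M. A. Garuti, \emph{Linear systems attached to cyclic inertia}, Proc. Sympos. Pure Math. 70 (2002), 377--386.

\bibitem{GM1} B. Green, M. Matignon, \emph{Liftings of Galois covers of smooth curves}, Compositio Math. 113 (1998), 237--272.

\bibitem{GM2} B. Green, M. Matignon, \emph{Order $p$ automorphisms of the open disc of a $p$-adic field}, J. Amer. Math. Soc. 12 (1999), 269--303.

\bibitem{He} Y. Henrio, \emph{Arbres de Hurwitz et automorphismes d'ordre $p$ des disques et des couronnes $p$-adiques formels}, arXiv:math/0011098.

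\bibitem{Hi} M. Hippold, \emph{The moduli space of twisted exact differential forms on curves in positive characteristic}, arXiv:2606.19241.

\bibitem{Ka} K. Kato, \emph{Vanishing cycles, ramification of valuations, and class field theory}, Duke Math. J. 55 (1987).

\bibitem{Mo} S. Mochizuki, \emph{Foundations of $p$-adic Teichm\"uller theory}, AMS/IP Stud. Adv. Math. 11, 1999.

\bibitem{Ob} A. Obus, \emph{A generalization of the Oort conjecture}, Comment. Math. Helv. 92 (2017).

\bibitem{OW} A. Obus, S. Wewers, \emph{Cyclic extensions and the local lifting problem}, Ann. of Math. 180 (2014).

\bibitem{Os} B. Osserman, \emph{Rational functions with given ramification in characteristic $p$}, Compositio Math. 142 (2006); arXiv:math/0407445.

\bibitem{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, \emph{Tautological relations via $r$-spin structures}, J. Algebraic Geom. 28 (2019).

\bibitem{Po} F. Pop, \emph{The Oort conjecture on lifting covers of curves}, Ann. of Math. 180 (2014).

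\bibitem{PZ} R. Pries, H. J. Zhu, \emph{The $p$-rank stratification of Artin-Schreier curves}, Ann. Inst. Fourier 62 (2012).

\bibitem{OSS} T. Sekiguchi, F. Oort, N. Suwa, \emph{On the deformation of Artin-Schreier to Kummer}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{Wa} Y. Wakabayashi, \emph{Moduli of Tango structures and dormant Miura opers}, Moscow Math. J. 20 (2020).

\end{thebibliography}

\end{document}
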